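\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}

\title{The limit profile for global spectrum fluctuations of the $\beta$-Hermite and $\beta$-Laguerre ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dumitriu and Edelman proved that any fixed number of traces of powers of a $\beta$-Hermite or $\beta$-Laguerre matrix are asymptotically jointly Gaussian. We let the number $k$ of traces depend arbitrarily on the size $n$, and find the asymptotic total variation distance to the Gaussian law for every $\beta>0$. The distance rises from $0$ to $1$ on the scale $k\asymp n^{1/3}$, along a profile given by the wave trace of the stochastic Airy operator. Below that scale its exact order is $k^3/n$. The same profile holds for all regular one-cut ensembles with analytic potential.
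\end{abstract}

\section{Introduction}

\subsection{How many traces are Gaussian?}

Draw one large symmetric Gaussian matrix of size $n$, scaled so that its spectrum fills $[-1,1]$. Evaluate the Chebyshev polynomials $T_1,T_2,\dots$ at the matrix, take traces, and standardize them. The list begins like a sample of independent standard normals. How far must one read to tell it from such a sample?

Two features of the spectrum suggest an answer:
\begin{itemize}
\item near $\pm1$ the eigenvalues are about $n^{-2/3}$ apart;
\item near $\pm1$ a polynomial of degree $k$ resolves distances of order $k^{-2}$.
\end{itemize}
Individual eigenvalues should thus become visible when $k\asymp n^{1/3}$. Indeed,
\[
T_{\lfloor\tau n^{1/3}\rfloor}\Big(1-\frac{y}{2n^{2/3}}\Big)\longrightarrow\cos(\tau\sqrt y).
\]
This gives one way to distinguish the two lists. A test may use any function of all $k$ numbers, however, so a better test might exist. We show that the edges of the spectrum account asymptotically for the whole difference between the two laws.

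\subsection{The ensembles and earlier work}

Let $\beta>0$, $\alpha=2/\beta$ and $n\ge2$. The scaled $\beta$-Hermite and $\beta$-Laguerre ensembles are the spectra of the tridiagonal models of \cite{DE02}. Their densities are proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta nx_i^2},\qquad
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i\lambda_i^{\frac\beta2(\frac n\gamma-n+1)-1}e^{-\frac{\beta n}{2\gamma}\lambda_i},
\]
where $\lambda_i>0$ and $0<\gamma<n/(n-1)$. We treat them together. Put
\[
s=\sqrt\gamma,\qquad w(x)=1+s^2+2sx.
\]
In the Laguerre case define $x_i$ by $\lambda_i=w(x_i)$, and regard the Hermite case as $\gamma=0$. Write $\tr f=\sum_if(x_i)$.

Let $\sigma_0$ be the semicircle law on $[-1,1]$, and let $\sigma$ be the probability measure with $w\,d\sigma=d\sigma_0$. For $\gamma>0$ this is the Mar\v{c}enko--Pastur law in the variable $x$. If $\gamma>1$, it has an atom of mass less than $1/n$ at $-1-O(n^{-2})$. Set
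\[
\mu=\tfrac14(\delta_1+\delta_{-1})-\frac{1_{|x|<1}\,dx}{2\pi\sqrt{1-x^2}},\qquad \nu=\sum_i\delta_{x_i}-n\sigma,
\]
\begin{equation}\label{Z}
Z_l=\frac{2}{\sqrt{\alpha l}}\big(\nu(T_l)-(\alpha-1)\mu(T_l)\big),\qquad l\ge1.
\end{equation}
Throughout, $G_1,G_2,\dots$ are independent standard normals, independent of the ensemble.

Written in the Chebyshev basis, the main theorems of Dumitriu and Edelman \cite{DE} say that $(Z_1,\dots,Z_k)\Rightarrow(G_1,\dots,G_k)$ for fixed $k$. The Hermite case is also contained in Johansson's theorem \cite{J}. Later work admits more general potentials \cite{BG,BLS} and rougher test functions; see \cite{Zh} and its references.

Closest to our subject are the quantitative results. Lambert, Ledoux and Webb \cite{LLW} used Stein's method to bound the Wasserstein distance for $k$ suitably cut off modes by $k^{8+\epsilon}n^{-1+\epsilon}$, for smooth one-cut potentials. Angst, Herry, Malicet and Poly \cite{AHMP} obtained the optimal rate $1/n$, in total variation for one statistic and in Wasserstein distance for a fixed number of them. On the circle, growing numbers of traces were studied by Webb \cite{W} and, in total variation for $\beta=2$, by Johansson and Lambert \cite{JL}. The use of traces of high degree to study the edge goes back to Soshnikov \cite{So}. Feldheim and Sodin \cite{FS} used Chebyshev polynomials of degree $n^{1/3}$ for this purpose, and Gorin and Shkolnikov \cite{GS} treated high powers for general $\beta$.

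\subsection{Statements of results}

We study
\[
d_{n,k}=\TV\big((Z_1,\dots,Z_k),(G_1,\dots,G_k)\big).
\]
Total variation is invariant under invertible affine maps. Hence $d_{n,k}$ is also the distance between the traces of the first $k$ powers and their Gaussian approximation. Let $d^*_{n,k}\le d_{n,k}$ be the distance from $(Z_1,\dots,Z_k)$ to the set of \emph{all} Gaussian laws on $\RR^k$.

Let $\Lambda_0<\Lambda_1<\cdots$ be the eigenvalues of the stochastic Airy operator $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}b'(x)$ on $(0,\infty)$, where $b'$ is white noise and the boundary condition is Dirichlet \cite{RRV}.

\begin{definition}
The standardized wave trace is the random distribution on $(0,\infty)$ given by
\[
\zeta(\tau)=\frac2{\sqrt{\alpha\tau}}\Big(\sum_{i\ge0}\cos\big(\tau\sqrt{\Lambda_i}\big)-\frac{\alpha-1}4\Big).
\]
Let $\mathsf P_t$ and $\mathsf Q_t$ be the laws of $\zeta$ and of white noise, restricted to $(0,t)$. Both are trivial for $t=0$. The profile is
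\[
\Psi_\beta(t_+,t_-)=\TV\big(\mathsf P_{t_+}\otimes\mathsf P_{t_-},\ \mathsf Q_{t_+}\otimes\mathsf Q_{t_-}\big),\qquad t_\pm\in[0,\infty).
\]
\end{definition}

The series converges in the sense of distributions because $\sum_i(1+|\Lambda_i|)^{-2}<\infty$ almost surely; see \eqref{count}. Define the two edge scales
\[
N_\pm=\big(n/w(\pm1)\big)^{1/3}\in(0,\infty],\qquad\text{where } w(\pm1)=(1\pm\sqrt\gamma)^2 .
\]

\begin{theorem}\label{main}
Fix $\beta>0$. As $n\to\infty$, uniformly in $\gamma\in[0,n/(n-1))$,
\begin{equation}\label{profile}
\sup_{k\ge1}\Big|d_{n,k}-\Psi_\beta\Big(\frac k{N_+},\frac k{N_-}\Big)\Big|\longrightarrow0 .
\end{equation}
For every finite $t$, the law $\mathsf P_t$ is absolutely continuous with respect to $\mathsf Q_t$. The function $\Psi_\beta$ is continuous, is strictly less than $1$, is comparable to $\min(1,t_+^3+t_-^3)$, and tends to $1$ as $t_++t_-\to\infty$. If $k^3/n\to\infty$, then even $d^*_{n,k}\to1$.
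\end{theorem}

Thus $d_{n,k}\to0$ if and only if $k^3/n\to0$, and $d_{n,k}\to1$ if and only if $k^3/n\to\infty$. The second theorem gives the order of the distance when it is small, including its dependence on $\beta$.

\begin{theorem}\label{rate}
Let $\kappa=\beta^{1/2}+\beta^{-3/2}$ and $\varepsilon=\kappa k^3/n$. There are absolute constants $c,C>0$, and constants $c_\beta,n_\beta>0$ depending only on $\beta$, such that for all $\gamma\in[0,n/(n-1))$:
\begin{enumerate}
\item[(a)] $d_{n,k}\le C\varepsilon$;
\item[(b)] $d_{n,k}\ge c\min(1,\varepsilon)$ if $k\ge4$ and $n\ge C\kappa$;
\item[(c)] $d^*_{n,k}\ge c_\beta\min(1,k^3/n)$ if $k\ge2$ and $n\ge n_\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (c), no correction of the mean or covariance improves the range $k=o(n^{1/3})$ or the rate. The condition $k\ge2$ is needed because $Z_1$ is exactly Gaussian in the Hermite case.
\end{remark}

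In Section \ref{s:mom} we bound polynomials in the $Z_l$. Section \ref{s:sub} turns these bounds into Theorem \ref{rate}, and Section \ref{s:crit} proves Theorem \ref{main}. In Section \ref{s:gen} we extend \eqref{profile} to general potentials.

\section{Deviation and moments}\label{s:mom}

\subsection{Integration by parts}

We begin with the loop equation of \cite{J}, in Chebyshev coordinates as in \cite{LLW}. Let $U_l$ be the Chebyshev polynomials of the second kind, with $U_{-1}=0$. They are orthonormal for $\sigma_0$. Write $f[x,y]=(f(x)-f(y))/(x-y)$. The generating function of the $U_l$ gives
\begin{equation}\label{dd}
U_{l-1}[x,y]=2\sum_{i=1}^{l-1}U_{i-1}(x)U_{l-i-1}(y).
\end{equation}
Define
\[
D_l=\frac{\sqrt\alpha}{2n\sqrt l}\sum_iw(x_i)U_{l-1}(x_i)\frac{\partial}{\partial x_i},\qquad
H_{lm}=\frac{\nu(wU_{l-1}U_{m-1})}{n},\qquad A_{lm}=\sqrt{\frac ml}\,H_{lm},
\]
\[
B_l=\frac{1}{2n\sqrt{\alpha l}}\Big(\nu^{\otimes2}\big((wU_{l-1})[\cdot,\cdot]\big)+(\alpha-1)\,\nu(wU_{l-1}')\Big).
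\]

\begin{lemma}\label{ibp}
If $\Phi$ is $C^1$ and $\Phi,\nabla\Phi$ grow at most polynomially, then
\[
\E[D_l\Phi]=\E[(Z_l-B_l)\Phi].
\]
Moreover, $D_lZ_m=\delta_{lm}+A_{lm}$.
\end{lemma}

\begin{proof}
The second formula follows from $T_m'=mU_{m-1}$ and $w\,d\sigma=d\sigma_0$.

For the first, let $\varpi$ be the one-particle weight in the variable $x$. Then $(w\varpi)'/\varpi=\frac\beta2w'-2\beta n(x+s)$, and $w\varpi$ vanishes at the ends of its support. Put $q=U_{l-1}$ and $h=wq$. The density is locally absolutely continuous in each variable, so we may integrate by parts. The divergence of $\sum_ih(x_i)\partial_i$ with respect to the ensemble is
\[
\frac1\alpha\Big(\sum_{i,j}h[x_i,x_j]+(\alpha-1)\tr(wq')-4n\tr\big((x+s)q\big)\Big).
\]
Substitute $\sum_i\delta_{x_i}=n\sigma+\nu$. Since $h[x,y]=w(y)q[x,y]+2sq(x)$, formula \eqref{dd} gives $\int h[x,y]\sigma(dy)=2U_{l-2}+2sU_{l-1}$.

The coefficient of $n^2$ in the bracket is therefore $-2\sigma(U_l+sU_{l-1})$. It vanishes, because $\sigma(1)=1$ and $\sigma(wU_l)=\delta_{l0}$ imply $\sigma(U_l)=(-s)^l$. The coefficient of $n$ is
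\[
4\nu(U_{l-2}-xU_{l-1})+(\alpha-1)\sigma_0(q')=-4\nu(T_l)+4(\alpha-1)\mu(T_l),
\]
since $\sigma_0(q')=1+(-1)^l=4\mu(T_l)$. The remaining terms give $B_l$.
\end{proof}

\subsection{The coefficients}

An \emph{array of order $r$} is a family $c=(c_\p)$ indexed by $r$-tuples $\p$ of positive integers. The \emph{degree} of $\p$ is $|\p|=p_1+\dots+p_r$.

Let $g_{lmp}$ and $h_{lp}$ be the coefficients of $T_p$ in $wU_{l-1}U_{m-1}$ and in $wU'_{l-1}$. Let $h_{lpq}$ be the coefficient of $T_p(x)T_q(y)$ in $(wU_{l-1})[x,y]$. Put $\mu_p=\mu(T_p)$. Since $\nu(1)=0$ and $\nu(T_p)=(\alpha-1)\mu_p+\frac12\sqrt{\alpha p}\,Z_p$, we have
\begin{equation}\label{AB}
A_{lm}=a_{lm}+\sum_pa_{lmp}Z_p,\qquad B_l=b_l+\sum_pb_{lp}Z_p+\sum_{p,q}b_{lpq}Z_pZ_q,
\end{equation}
where
\begin{gather*}
a_{lm}=\frac{\alpha-1}n\sqrt{\frac ml}\sum_pg_{lmp}\mu_p,\qquad
a_{lmp}=\frac{\sqrt\alpha}{2n}\sqrt{\frac{mp}l}\,g_{lmp},\qquad
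b_{lpq}=\frac{\sqrt\alpha}{8n}\sqrt{\frac{pq}l}\,h_{lpq},\\
b_{lp}=\frac{\alpha-1}{4n}\sqrt{\frac pl}\Big(h_{lp}+2\sum_qh_{lpq}\mu_q\Big),\qquad
b_l=\frac{(\alpha-1)^2}{2n\sqrt{\alpha l}}\Big(\sum_ph_{lp}\mu_p+\sum_{p,q}h_{lpq}\mu_p\mu_q\Big).
\end{gather*}
Counting degrees shows that
\begin{equation}\label{tri}
g_{lmp}=0\text{ unless }p<l+m,\qquad h_{lp}=0\text{ unless }p<l,\qquad h_{lpq}=0\text{ unless }p+q<l.
\end{equation}
To leading order, each array in \eqref{AB} is a sum of two terms, one for each edge.

\begin{lemma}\label{coef}
Let $c$ be one of the five arrays in \eqref{AB}, and let $r$ be its order. There is a continuous function $\mathsf c$ on $[0,\infty)^r$, homogeneous of degree $3-r/2$ and depending only on $\beta$, such that for all indices at most $K$,
\begin{equation}\label{shape}
n\,c_\p=\sum_{\eta=\pm1}w(\eta)\,\eta^{|\p|}\,\mathsf c(\p)+O\big(\kappa K^{(5-r)/2}\big),\qquad
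|c_\p|\le C\,\frac{\kappa K^3}n\,K^{-r/2}.
\end{equation}
The constants are absolute.
\end{lemma}

\begin{proof}
We have $U_{l-1}(\cos\theta)=\sum_je^{ij\theta}$, summed over $|j|<l$ with $j+l$ odd. Together with \eqref{dd} and $T_j'=jU_{j-1}$, this gives the following formulas for $w=1$, with no error terms:
\begin{equation}\label{gh}
\begin{split}
g_{lmp}&=\sum_\eta w(\eta)\eta^{l+m+p}\min\Big(l,m,\frac{l+m-p}2\Big)_++O(1),\\
h_{lpq}&=2\sum_\eta w(\eta)\eta^{l+p+q}(l-p-q)_++O(1),\\
h_{lp}&=\frac12\sum_\eta w(\eta)\eta^{l+p}(l^2-p^2)_++O(l).
\end{split}
\end{equation}
In general write $w(\cos\theta)=\sum_jw_je^{ij\theta}$. Multiplication by $w$ convolves one index with $(w_j)$, and $\sum_jw_j\eta^j=w(\eta)$. The Lipschitz bounds of the displayed functions then give \eqref{gh} for general $w$. We also obtain $|g_{lmp}|\le Cl$.

Next, $\mu_p$ is $1/2$ for even $p$ and $0$ for odd $p$. A sum against $\mu_p$ is thus a Riemann sum for $\frac14\int_0^\infty dp$. The total error is $O(K)$ in $\sum g_{lmp}\mu_p$ and $\sum h_{lpq}\mu_q$, and it is $O(K^2)$ in the sums defining $b_l$.

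The main terms in \eqref{gh} vanish at least linearly at $l=0$, so they remain continuous after division by $\sqrt l$. Finally, $\sqrt\alpha$, $|\alpha-1|$ and $(\alpha-1)^2/\sqrt\alpha$ are all $O(\kappa)$.
\end{proof}

\subsection{Polynomials in the traces}

For a finitely supported array put $\langle c,Z\rangle=\sum_\p c_\p Z_{p_1}\cdots Z_{p_r}$. The next lemma requires $K^3/n$ to be bounded, but not to be small.

\begin{lemma}\label{mom}
Suppose $\kappa K^3/n\le\bar\varepsilon$. If $c$ has order $r$ and is supported on indices at most $K$, then for all $q<\infty$,
\[
\|\langle c,Z\rangle\|_{L^q}\le C(r,q,\bar\varepsilon)\,K^{r/2}\max_\p|c_\p|.
\]
The same holds with $G$ in place of $Z$.
\end{lemma}

\begin{proof}
By taking tensor powers and enlarging $K$, it suffices to bound $|\E\langle c,Z\rangle|$ when $c$ is supported on $|\p|\le K$ and $|c_\p|\le K^{-r/2}$. Lemma \ref{ibp} gives
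\[
\E[Z_lZ_{m_2}\cdots Z_{m_r}]=\sum_{i=2}^r\E\Big[(\delta_{lm_i}+A_{lm_i})\prod_{j\ne i}Z_{m_j}\Big]+\E[B_lZ_{m_2}\cdots Z_{m_r}].
\]
Thus $\E\langle c,Z\rangle=\E\langle\cL c,Z\rangle$ for $r\ge1$, where $\cL c$ is the formal sum of the arrays produced by the following operations:
\begin{enumerate}
\item[(i)] for $2\le i\le r$, sum the first and $i$th indices $(l,m)$ against $\delta_{lm}$, $a_{lm}$ or $a_{lmp}$;
\item[(ii)] sum the first index $l$ against $b_l$, $b_{lp}$ or $b_{lpq}$.
\end{enumerate}
The new indices $p,q$ are placed in front. Let $\cL$ annihilate scalars, and let $(\cdot)_0$ denote the scalar part. By \eqref{tri}, $\cL$ lowers the degree, so
\begin{equation}\label{series}
\E\langle c,Z\rangle=\sum_{j\ge0}(\cL^jc)_0 .
\end{equation}

Say that an array of order $r$ has \emph{majorant} $\omega$ if $|c_\p|\le K^{-r/2}\omega(|\p|)/\sqrt{r!}$. We only use majorants that vanish above $K$. An output entry of degree $d$ receives contributions only from input entries of degree $d'>d$. Given $d'$, there is at most one choice of $l$ in (ii) and in the $\delta$ term. There are at most $K$ choices of $(l,m)$ in the other terms.

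By \eqref{shape}, the parts of $\cL c$ of orders $r-2$, $r-1$, $r$, $r+1$ are therefore bounded by
\[
CrK^{-1},\quad CrK^{-1/2},\quad CK^{-1},\quad CK^{-3/2}\qquad\text{times}\qquad \frac{K^{-r/2}}{\sqrt{r!}}\sum_{d'>d}\omega(d').
\]
So each of these four arrays has majorant $C\sqrt{r+1}\,K^{-1}\sum_{d'>d}\omega(d')$.

There are at most $K^j/j!$ strictly decreasing sequences of length $j$ in $\{1,\dots,K\}$. Hence $\cL^jc$ is a sum of at most $4^j$ arrays, each with majorant at most
\begin{equation}\label{maj}
C^j\sqrt{(r+j)!}\,\big/\,j!\,.
\end{equation}
The resulting bound for \eqref{series} is summable. For $G$ the same proof applies with $A=B=0$.
\end{proof}

\section{Fluctuations below the scale $n^{1/3}$}\label{s:sub}

The idea is as follows. If $A$ and $B$ vanished, Lemma \ref{ibp} would be Stein's characterization of the Gaussian. Used directly, it controls only smooth functions of $Z$. We first invert the matrix $I+A$, as in Malliavin's integration by parts, which moves the whole error onto undifferentiated test functions. We then use the Ornstein--Uhlenbeck solution of Stein's equation. See \cite{NP} for both devices.

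\subsection{A Stein identity}\label{s:stein}

Write $Z=(Z_l)_{l\le k}$, $B=(B_l)_{l\le k}$, $A=(A_{lm})_{l,m\le k}$ and $R=(I+A)^{-1}$. In this subsection $j,l,m\le k$ and $p\le3k$.

Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$. For $L\ge1$ put
\[
\chi=\chi_0\big(\|R-I\|_\HS^2/L^2\big),
\]
with $\chi=0$ where $I+A$ is singular. This is a smooth function of $A$. On its support, the operator norm of $R$ and $\|\partial\chi/\partial A\|_\HS$ are bounded in terms of $L$ only. Define
\[
\rho_j=\chi\,\big(R(AZ+B)\big)_j+\sum_lD_l(\chi R_{jl}).
\]

Let $\Phi:\RR^k\to\RR^k$ be smooth and bounded, with bounded derivative. Apply Lemma \ref{ibp} to $\chi R_{jl}\Phi_j(Z)$, sum over $j$ and $l$, and use $RZ=Z-RAZ$. The result is
\begin{equation}\label{stein}
\E\big[\chi\,\big(Z\cdot\Phi(Z)-\operatorname{div}\Phi(Z)\big)\big]=\E[\Phi(Z)\cdot\rho].
\end{equation}

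To compute $\rho$, set
\[
\rho^0_j=(AZ)_j+B_j-\sum_ma_{jmm},\qquad S_{mp}=1_{p>k}\sum_lR_{ml}A_{lp},\qquad u_p=\sum_{l,m}a_{lmp}\frac{\partial\chi}{\partial A_{lm}}.
\]
We have $D_lR=-R(D_lA)R$ and $D_lA_{jm}=\sum_pa_{jmp}(\delta_{lp}+A_{lp})$. Also $\sum_lR_{ml}(\delta_{lp}+A_{lp})=\delta_{mp}+S_{mp}$. It follows that
\begin{equation}\label{rho}
\big((I+A)\rho\big)_j=\chi\rho_j^0-\chi\sum_{m,p}a_{jmp}S_{mp}+u_j+\sum_pA_{jp}u_p .
\end{equation}

Suppose $\varepsilon\le\bar\varepsilon$. Lemmas \ref{coef} and \ref{mom} give $\|A_{lp}\|_{L^q}\le C\varepsilon/k$, $\|\rho_j^0\|_{L^q}\le C\varepsilon/\sqrt k$ and $\sum a_{lmp}^2\le C\varepsilon^2$. Hence
\begin{equation}\label{sizes}
\|(A_{lp})\|_\HS,\quad\|\chi S\|_\HS,\quad|\rho^0|,\quad|u|,\quad|\rho|\qquad\text{are $O(\varepsilon)$ in every $L^q$,}
\end{equation}
with constants depending only on $q$, $L$ and $\bar\varepsilon$.

\begin{lemma}\label{ou}
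Let $\Pi$ be an orthogonal projection of $\RR^k$, and let $\Pi^\perp=I-\Pi$. Let $f$ be smooth with bounded derivatives and $|f|\le1$. Put $\bar f(z)=\E f(\Pi z+\Pi^\perp G)$. Then
\[
\big|\E[\chi\,(f-\bar f)(Z)]\big|\le\frac\pi2\,\E|\Pi^\perp\rho|.
\]
\end{lemma}

\begin{proof}
Let $P_\tau$ be the Ornstein--Uhlenbeck semigroup in the directions of $\Pi^\perp$, and put $\Phi=\int_0^\infty\Pi^\perp\nabla P_\tau f\,d\tau$. Then $z\cdot\Phi-\operatorname{div}\Phi=f-\bar f$. Mehler's formula gives $|\Phi|\le\int_0^\infty e^{-\tau}(1-e^{-2\tau})^{-1/2}d\tau=\pi/2$. Now use \eqref{stein}.
\end{proof}

\subsection{The upper and lower bounds}

\begin{proof}[Proof of Theorem \ref{rate}]
For (a) we may assume $\varepsilon\le1$. Take $L=1$. When $\|A\|_\HS\le1/2$ we have $\chi=1$ and $u=0$. By \eqref{sizes}, this event fails with probability $O(\varepsilon^4)$. Lemma \ref{ou} with $\Pi=0$ now proves (a).

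For the lower bounds we compute the first correction to the Gaussian law. By \eqref{rho} and \eqref{sizes}, $\E|\rho-\rho^0|=O(\varepsilon^2)$. With $f$ and $\Phi$ as in Lemma \ref{ou} and $\Pi=0$, we get
\[
\E f(Z)-\E f(G)=\E[\Phi(Z)\cdot\rho^0]+O(\varepsilon^2).
\]
The vector $\rho^0$ is a polynomial in $Z_1,\dots,Z_{3k}$. By (a), these variables can be coupled to equal $G_1,\dots,G_{3k}$ outside an event of probability $O(\varepsilon)$. By Cauchy--Schwarz and Lemma \ref{mom}, replacing $Z$ by $G$ on the right costs $O(\varepsilon^{3/2})$.

After averaging over the $G_p$ with $p>k$, the coordinate $\rho_l^0$ becomes
\[
e_l+\sum_{m\le k}e_{lm}G_m+\sum_{m,p\le k}e_{lmp}:\!G_mG_p\!:\,,
\]
where colons denote Wick products and
\[
e_l=b_l+\sum_pb_{lpp},\qquad e_{lm}=a_{lm}+b_{lm},\qquad e_{lmp}=a_{lmp}+b_{lmp}.
\]
Integrate by parts, and use that $P_\tau$ multiplies a Wick product of degree $r$ by $e^{-r\tau}$. Uniformly in $f$, we obtain
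\begin{equation}\label{edge}
\E f(Z)=\E[f(G)(1+\mathcal E)]+O(\varepsilon^{3/2}),
\end{equation}
\[
\mathcal E=\sum e_lG_l+\frac12\sum e_{lm}:\!G_lG_m\!:+\frac13\sum e_{lmp}:\!G_lG_mG_p\!:\,,
\]
with all indices at most $k$.

Let $Y=k^{-1/2}\sum_{l\le k}Z_l$, and let $\mathrm{He}_r$ be the monic Hermite polynomials. By \eqref{edge}, the law of $Y$ is within $O(\varepsilon^{3/2})$ of the signed measure with density $1+\sum_{r=1}^3\theta_r\mathrm{He}_r$ relative to $N(0,1)$. Here
\[
\theta_1=k^{-1/2}\sum e_l,\qquad\theta_3=\tfrac13k^{-3/2}\sum e_{lmp}.
\]
Since $w_j\ge0$ and $w_0\ge1$, the numbers $g$ and $h$ are at least as large as their values for $w=1$, which are nonnegative.

For $\theta_3$, keep only the $a_{lmp}$ with indices in $[3k/4,k]$ and even sum. For bounded $k$, keep only $a_{121}$. This gives $\theta_3\ge c\sqrt\alpha\,k^3/n$ for $k\ge2$. For $\theta_1$, keep only the terms $h_{lp}\mu_p$ in $b_l$, with $l\ge4$ even. This gives $\theta_1\ge c(\alpha-1)^2\alpha^{-1/2}k^3/n$ for $k\ge4$.

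Thus $\theta_1+\theta_3\ge c\varepsilon$ for $k\ge4$. All norms on cubic polynomials are equivalent, so (b) holds when $\varepsilon$ is below a small absolute constant $\varepsilon_0$.

For (c), suppose that $\varepsilon$ is small and that $N(m,v)$ is within $\varepsilon$ of the law of $Y$. By (a), $|m|+|v-1|=O(\varepsilon)$. Its density relative to $N(0,1)$ is then $1+m\mathrm{He}_1+\frac{v-1}2\mathrm{He}_2+O(\varepsilon^2)$ in $L^1$. Its distance from the law of $Y$ is therefore at least $c\theta_3-C\varepsilon^{3/2}$. This proves (c) for $\varepsilon\le\varepsilon_0(\beta)$.

Finally, both distances are nondecreasing in $k$. If $\varepsilon>\varepsilon_0$, take the largest $k'$ with $\kappa k'^3/n\le\varepsilon_0$. The assumption on $n$ ensures $k'\ge4$, and then $\kappa k'^3/n\ge\varepsilon_0/8$. The bounds for $k'$ give (b) and (c) for $k$.
\end{proof}

\section{Fluctuations on the scale $n^{1/3}$}\label{s:crit}

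Fix $\beta$ and consider a sequence of ensembles along which $\gamma$ converges. Let $\cS$ be the set of signs $\eta$ with $\lim w(\eta)>0$. It always contains $+$, and $N_\eta\asymp n^{1/3}$ for $\eta\in\cS$. Constants may now depend on $\beta$ and on the sequence. We use Lemma \ref{mom} only with $K\asymp n^{1/3}$. By homogeneity, \eqref{shape} becomes
\begin{equation}\label{shape2}
c_\p=\sum_{\eta\in\cS}N_\eta^{-r/2}\,\eta^{|\p|}\,\mathsf c(\p/N_\eta)+o(n^{-r/6}),
\end{equation}
uniformly for $|\p|=O(n^{1/3})$.

Here is the plan. On this scale $\rho$ is no longer small. By \eqref{shape2}, however, $\rho_j$ is a slowly varying function of $j$ plus $(-1)^j$ times another such function. Hence $\rho$ lies almost entirely in a subspace of bounded dimension. Lemma \ref{ou} makes $Z$ nearly Gaussian in all the other directions. In the remaining directions, $Z$ converges to the wave trace.

\subsection{Convergence to the wave trace}

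For $\eta\in\cS$ and $\phi\in C_c([0,\infty))$ put
\[
\zeta_n^\eta(\phi)=N_\eta^{-1/2}\sum_{l\ge1}\eta^l\phi(l/N_\eta)Z_l .
\]

\begin{lemma}\label{fact}
There is a functional $\mathfrak m$, depending only on $\beta$, such that
\[
\E\prod_{\eta\in\cS}\prod_{i=1}^{r_\eta}\zeta_n^\eta(\phi_i^\eta)\longrightarrow\prod_{\eta\in\cS}\mathfrak m(\phi_1^\eta,\dots,\phi_{r_\eta}^\eta).
\]
\end{lemma}

\begin{proof}
Consider a sequence of arrays supported on $|\p|=O(n^{1/3})$. Say that it has signs $\eta_1,\dots,\eta_r\in\cS$ and shape $\phi\in C_c([0,\infty)^r)$ if, uniformly,
\[
c_\p=\phi\Big(\frac{p_1}{N_{\eta_1}},\dots,\frac{p_r}{N_{\eta_r}}\Big)\prod_i\eta_i^{p_i}N_{\eta_i}^{-1/2}+o(n^{-r/6}).
\]
By \eqref{shape2}, each operation (i) or (ii) applied to such an array is a Riemann sum. Alternating Riemann sums of continuous functions tend to zero. An operation (i) therefore survives only if $\eta_i=\eta_1$, and only the term $\eta=\eta_1$ of \eqref{shape2} contributes.

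The output again has a shape, and its new indices have sign $\eta_1$. The new shape is the integral of $\phi$ against $\mathsf c$, or along the diagonal for the $\delta$ term. This rule depends only on $\beta$.

Start with the product in the statement, listing the indices of sign $+$ first. In the limit, $\cL$ acts only on these indices until none remain, and then on the others. Thus $(\cL^jc)_0$ converges to $\sum_{j_++j_-=j}\mathfrak m_{j_+}(\phi^+)\mathfrak m_{j_-}(\phi^-)$, where $\mathfrak m_j$ is the corresponding limit for a single sign. Sum over $j$ in \eqref{series}, using \eqref{maj} and dominated convergence.
\end{proof}

Let $\cA=\sum_i\delta_{\Lambda_i}$. We use the following results of Ram\'irez, Rider and Vir\'ag \cite[Theorems 1.1--1.3 and Sections 2--3]{RRV}.
\begin{enumerate}
\item[(A1)] In the Hermite case, any fixed number of the smallest points $2n^{2/3}(1-x_i)$ converge jointly in law to $\Lambda_0,\Lambda_1,\dots$.
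\item[(A2)] For each $y$, the count $\cA(-\infty,y]$ is dominated by a geometric random variable.
\item[(A3)] $\PP(\Lambda_0<-y)=\exp(-(\frac23\beta+o(1))y^{3/2})$ as $y\to\infty$.
\item[(A4)] $\Lambda_0$ is the minimum of the quadratic form of the operator on unit vectors, and this minimum is attained.
\end{enumerate}
Fact (A4) implies that the law of $\Lambda_0$ has no atoms. Indeed, condition on the part of $b'$ orthogonal to $e^{-x}$. Then $\Lambda_0$ is strictly increasing in the remaining Gaussian coordinate.

For even $\psi\in C_c^\infty(\RR)$ put
\[
F_\psi(y)=\int_0^\infty\psi(\tau)\cos(\tau\sqrt y)\,d\tau,\qquad
f_{n,\psi}^\eta(x)=\frac1{2N_\eta}\sum_{l\in\mathbb Z}\psi(l/N_\eta)\,T_{|l|}(\eta x).
\]

\begin{proposition}\label{airy}
Let $\cA^\eta$, $\eta\in\cS$, be independent copies of $\cA$, with standardized wave traces $\zeta^\eta$. Then $\tr f^\eta_{n,\psi}\Rightarrow\cA^\eta(F_\psi)$, jointly in $\eta$ and $\psi$. Also $\zeta_n^\eta(\phi)\Rightarrow\zeta^\eta(\phi)$, jointly in $\eta$ and $\phi\in C_c^\infty(0,\infty)$.
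\end{proposition}

Convergence of the point process at a single soft edge is known \cite{RRV,BEY,LVX}, and Bourgade and Huang \cite{BH} characterize edge limits by loop equations. We need both edges jointly, with these particular test functions. We give a moment argument in the manner of \cite{So}.

\begin{proof}
Write $N=N_\eta$, $\eta x=\cos\theta$ and $y=2N^2(1-\eta x)$. Let $\Xi_n^\eta$ be the point process of the $y_i$. The density of $\sigma$ in the variable $\theta\in[0,\pi]$ is $\frac2\pi\sin^2\theta/w$. It is at most $C\theta^2$, because $w\ge c\sin^2\theta$ and $w$ is bounded below near $\eta$. The possible atom of $\sigma$ contributes $O(1)$ in Step 1 and $o(1)$ in Step 2.

\emph{Step 1: counts.} For $1\le m\le N$ consider the polynomial
\[
J_m(x)=\Big(\frac{1-T_m(\eta x)}{m^2(1-\eta x)}\Big)^2 .
\]
On $[-1,1]$ it is at most $C\min(1,(m\theta)^{-4})$. Hence $n\sigma(J_m)\le C(N/m)^3$, and the Chebyshev coefficients of $J_m$ are $O(1/m)$. Lemma \ref{mom} then gives $\|\tr J_m\|_{L^q}\le C_q(N/m)^3$.

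Also $J_m\ge c$ where $\eta x\ge1-m^{-2}$. Taking $m=\lfloor N/\sqrt y\rfloor$, or using the total count $n$ if $y>N^2$, we find
\begin{equation}\label{count}
\|\Xi_n^\eta(-\infty,y]\|_{L^q}\le C_q\,y^{3/2},\qquad y\ge1.
\end{equation}
Taylor expansion of $T_m$ at $1$ gives $J_{\lfloor N\rfloor}\ge cy^2$ for $y<0$. So the negative part of the lowest point of $\Xi_n^\eta$ is tight. Pass to a subsequence along which $(\Xi_n^\eta)_\eta$ converges in law to some $(\Xi^\eta)_\eta$. The limits are bounded below almost surely and satisfy \eqref{count}.

\emph{Step 2: linear statistics.} Let $f=f_{n,\psi}^\eta$, with $\psi$ supported in $[-T,T]$. Poisson summation gives $f=\sum_{j\in\mathbb Z}F_\psi(N^2(\theta+2\pi j)^2)$. Hence $f\to F_\psi(y)$ locally uniformly in $y$. Moreover, for every $M$,
\[
|f|\le C_M(1+N|\theta|)^{-M}e^{TN|\operatorname{Im}\theta|},\qquad0\le\operatorname{Re}\theta\le\pi .
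\]
In particular $|f|\le C(1+y)^{-2}$ for $|x|\le1$.

For $\eta x<-1$ the same bound gives $|f|\le C_MN^{-M}T_K(x)^2$, where $K=\lceil TN\rceil$. Lemma \ref{mom} gives $\E\tr T_K^2=O(n)$, so these points are negligible. Together with Step 1, this shows that $\tr f\Rightarrow\Xi^\eta(F_\psi)$, jointly in $\eta$ and $\psi$.

By dominated convergence, $\mu(f)\to F_\psi(0)/4$ and $n\sigma(f)\to\frac2\pi\int_0^\infty F_\psi(v^2)v^2dv=-\psi''(0)$. Therefore
\begin{equation}\label{link}
\tr f=\frac{\sqrt\alpha}2\,\zeta_n^\eta(\sqrt\tau\,\psi)-\psi''(0)+\frac{\alpha-1}4\int_0^\infty\psi+o(1),
\end{equation}
with a deterministic error. All moments of $\tr f$ are thus bounded, and they pass to the limit.

In the Hermite case $\Xi^+$ has the law of $\cA$, by (A1). Lemma \ref{fact} and \eqref{link} now show that in every case the variables $\Xi^\eta(F_\psi)$ have the same mixed moments as the variables $\cA^\eta(F_\psi)$.

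\emph{Step 3: identification.} For $h>0$ let
\begin{equation}\label{heat}
\psi_j(\tau)=(\pi h)^{-1/2}e^{-\tau^2/4h}\chi_0(\tau^2/j^2).
\end{equation}
Then $F_{\psi_j}(y)\to e^{-hy}$, and $|F_{\psi_j}(y)|\le C_he^{hy_-}(1+y_+)^{-2}$. So $\Xi^\eta(F_{\psi_j})\to\Xi^\eta(e^{-hy})$ almost surely, and likewise for $\cA^\eta$.

For $\cA^\eta$ the convergence holds in every $L^q$, by (A3) and \eqref{count}. The even moments of differences agree, so it holds in every $L^q$ for $\Xi^\eta$ too. Hence the joint moment measures of $(\Xi^\eta)$ and $(\cA^\eta)$ have the same finite Laplace transforms on the open positive orthant, and they coincide. By (A2), these measures determine the law. This proves the first assertion, and \eqref{link} gives the second.
\end{proof}

\subsection{Reduction to finitely many directions}

Suppose now that $k/N_\eta\to t_\eta\in(0,\infty)$ for $\eta\in\cS$, and put $t_\eta=0$ for $\eta\notin\cS$.

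For $\eta\in\cS$, apply Gram--Schmidt to a countable sequentially dense subset of $C_c^\infty(0,t_\eta)$. This gives an orthonormal basis $(\phi_i^\eta)_{i\ge1}$ of $L^2(0,t_\eta)$. The pairings with this basis generate the $\sigma$-field on distributions. The vectors
\[
v^{\eta,i}=\big(N_\eta^{-1/2}\eta^l\phi_i^\eta(l/N_\eta)\big)_{l\le k}
\]
are asymptotically orthonormal. Let $\Pi$ be the projection onto the span of those with $i\le i_0$. Recall that $\chi$ and $\rho$ depend on the cutoff level $L$.

\begin{Claim}\label{inv}
$\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\E(1-\chi)=0$.
\end{Claim}

\begin{Claim}\label{low}
For each $L$, $\displaystyle\lim_{i_0\to\infty}\limsup_{n\to\infty}\E|\Pi^\perp\rho|=0$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{inv}]
Let $H^{(K)}=(H_{lm})_{l,m\le K}$, $H=H^{(k)}$ and $\Delta=\operatorname{diag}(1,\dots,k)$. Since $|g_{lmp}|\le Cl$, Lemma \ref{mom} gives $\|H_{lm}\|_{L^2}\le Clk/n$ for $l,m\le3k$. Thus $\|H^{(3k)}\|_\HS$ and $\sqrt k\,\|\Delta^{-1/2}H\|_\HS$ are tight. We also have
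\[
R-I=-\Delta^{-1/2}H(I+H)^{-1}\Delta^{1/2}.
\]
It therefore suffices to prove a deterministic statement: if $\|H^{(3k)}\|_\HS\le M$ and $k$ is large, then $I+H\ge c(M)>0$.

In the basis $U_{l-1}$, the matrix $I+H^{(3k)}$ represents the nonnegative form
\[
\Gamma(f,g)=\frac1n\tr(wfg)
\]
on polynomials of degree less than $3k$. Fix an integer $j>4M^2$. Every $j$-dimensional space of such polynomials contains some $f\ne0$ with $\Gamma(f,f)\ge\frac12\sigma_0(f^2)$. Otherwise the compression of $H^{(3k)}$ to that space would have squared Hilbert--Schmidt norm at least $j/4$.

Let $q$ have degree less than $k$, with $\sigma_0(q^2)=1$, and put $m=\lfloor k/j\rfloor$. Apply the last observation to the space $\{qP(T_m):\deg P<j\}$. We obtain $f=qP(T_m)$, which we normalize by $\max_{[-1,1]}|P|=1$. By Cauchy--Schwarz,
\[
\tfrac12\sigma_0(f^2)\le\Gamma\big(q,qP(T_m)^2\big)\le\Gamma(q,q)^{1/2}(1+M)^{1/2}.
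\]

It remains to bound $\sigma_0(f^2)$ from below in terms of $j$. Sorting frequencies modulo $m$, write
\[
q(\cos\theta)\sin\theta=\sum_{r=0}^{m-1}e^{ir\theta}q_r(m\theta),
\]
where the $q_r$ are trigonometric polynomials of degree at most $2j+1$. The summands are orthogonal on the circle, and they remain so after multiplication by $P(\cos m\theta)$. A product of nonzero trigonometric polynomials is nonzero. By compactness in finite dimension, $\|q_r\,P(\cos\cdot)\|_2^2\ge c_j\|q_r\|_2^2$ with $c_j>0$. Summing over $r$ gives $\sigma_0(f^2)\ge c_j$.
\end{proof}

\begin{proof}[Proof of Claim \ref{low}]
Put $\rho_p=0$ for $p>k$, and rewrite \eqref{rho} as
\[
\rho_j=\chi\rho_j^0-\chi\sum_{m,p}a_{jmp}S_{mp}+\sum_{l,m}a_{lmj}\frac{\partial\chi}{\partial A_{lm}}+\sum_pA_{jp}(u_p-\rho_p).
\]
Expand $\rho_j^0$ and $A_{jp}$ by \eqref{AB}. In each resulting term, the index $j$ occurs only in one of the five arrays. So each term has the form $\sum_\p c_{j,\p}W_\p$, up to the position of $j$. Here $W$ is a random array of some order $r\le2$ that does not depend on $j$.

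Every such $W$ satisfies
\begin{equation}\label{tame}
\Big\|\sum_\p e_\p W_\p\Big\|_{L^2}\le Ck^{r/2}\max_\p|e_\p|\qquad\text{for all deterministic }e.
\end{equation}
For the terms of $\rho^0_j$ this follows from Lemma \ref{mom}, or directly for $\sum_ma_{jmm}$. For $\chi S$, $\partial\chi/\partial A$ and $u-\rho$, it follows from Cauchy--Schwarz and the bounds of Section \ref{s:stein}. For $W_{pq}=(u_p-\rho_p)Z_q$, apply Cauchy--Schwarz in $p$ and then Lemma \ref{mom} to each sum $\sum_qe_{pq}Z_q$.

By \eqref{shape2} and \eqref{tame}, uniformly in $j\le k$,
\[
\rho_j=\sum_{\eta\in\cS}N_\eta^{-1/2}\eta^j\varrho_n^\eta(j/N_\eta)+o(k^{-1/2})\qquad\text{in }L^2(\PP).
\]
The maps $\varrho_n^\eta:[0,t_\eta+1]\to L^2(\PP)$ are uniformly bounded and equicontinuous, because the functions $\mathsf c$ are continuous.

Given $\delta>0$, choose a finite continuous partition of unity $(\varphi_i)$ and points $\tau_i$, independent of $n$, such that $\varrho_n^\eta$ is uniformly within $\delta$ of $\sum_i\varphi_i\,\varrho_n^\eta(\tau_i)$. Since $(\phi_i^\eta)$ is a basis, each vector $(N_\eta^{-1/2}\eta^j\varphi_i(j/N_\eta))_{j\le k}$ has $\Pi^\perp$-component tending to zero as $n\to\infty$ and then $i_0\to\infty$. The limit in the claim is thus $O(\delta)$.
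\end{proof}

\subsection{The profile}

\begin{proposition}\label{window}
Under the assumptions of the previous subsection, $d_{n,k}\to\Psi_\beta(t_+,t_-)$, and $\mathsf P_{t_+}\ll\mathsf Q_{t_+}$.
\end{proposition}

\begin{proof}
For $\delta>0$ let $\widetilde Z=\Pi Z+\delta\,\Pi G+\Pi^\perp G$. Take $f$ and $\bar f$ as in Lemma \ref{ou}, and let $v$ lie in the range of $\Pi$. Apply \eqref{stein} to $\Phi(z)=\bar f(z+\tau v)v$ and integrate over $\tau\in[0,1]$. This gives
\[
\big|\E[\chi\,(\bar f(Z+v)-\bar f(Z))]\big|\le|v|\big(\E|\Pi Z|+\E|\rho|\big)\le C(i_0,L)\,|v|.
\]
Average over $v=\delta\,\Pi G$ and use Lemma \ref{ou}. We obtain
\[
\TV(Z,\widetilde Z)\le\E(1-\chi)+\E|\Pi^\perp\rho|+C(i_0,L)\,\delta .
\]
Given $\epsilon>0$, the two claims let us choose $L$, then $i_0$, then $\delta$, so that $\limsup_n\TV(Z,\widetilde Z)\le\epsilon$.

Let $\xi=(\zeta^\eta(\phi_i^\eta))_{\eta,i}$, and let $\xi^0$ be an independent family of standard normals with the same index set. Then $\Psi_\beta(t_+,t_-)=\TV(\xi,\xi^0)$. Let $\tilde\xi$ equal $\xi+\delta\xi^0$ in the coordinates $i\le i_0$, and $\xi^0$ in the others.

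By Proposition \ref{airy}, the scalar products of $Z$ and of $\widetilde Z$ with the vectors $v^{\eta,i}$ converge in finite-dimensional distributions to $\xi$ and $\tilde\xi$. Total variation is lower semicontinuous, so $\TV(\xi,\tilde\xi)\le\epsilon$.

In fixed dimension, convolution with a Gaussian turns weak convergence into convergence in total variation. Hence
\[
\TV(\widetilde Z,G)=\TV(\Pi Z+\delta\,\Pi G,\ \Pi G)\longrightarrow\TV(\tilde\xi,\xi^0).
\]
Altogether, $\limsup_n|d_{n,k}-\Psi_\beta(t_+,t_-)|\le2\epsilon$.

Finally, the law of $\tilde\xi$ is absolutely continuous with respect to that of $\xi^0$. Since $\epsilon$ is arbitrary, so is the law of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{window} gives $\mathsf P_t\ll\mathsf Q_t$ for all $t$, and hence $\Psi_\beta<1$. The densities $d\mathsf P_t/d\mathsf Q_t$ form a martingale in the Brownian filtration. They are therefore continuous in $L^1$, and $\Psi_\beta$ is continuous.

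Taking $\gamma=1$ in Proposition \ref{window} and Theorem \ref{rate} gives $\Psi_\beta(t,0)\asymp\min(1,t^3)$. The value $\Psi_\beta(t_+,t_-)$ lies between the maximum and the sum of $\Psi_\beta(t_+,0)$ and $\Psi_\beta(t_-,0)$. This gives the stated order of $\Psi_\beta$.

Suppose next that $k^3/n\to\infty$, passing to a subsequence along which $\gamma$ converges. Almost surely, $h^{-1}\log\cA(e^{-hy})\to-\Lambda_0$ as $h\to\infty$. By Proposition \ref{airy}, \eqref{heat} and a diagonal argument, there are $h_n\to\infty$ and polynomials $f_n$ of degree at most $k$ such that
\[
h_n^{-1}\log|\tr f_n|\Rightarrow-\Lambda_0 .
\]
As $X$ ranges over all Gaussian variables that are not identically zero, the family $\log|X|-\log\|X\|_{L^2}$ is tight. So for any such Gaussians $X_n$, the variable $h_n^{-1}\log|X_n|$ concentrates on an interval of length $o(1)$. The law of $\Lambda_0$ has no atoms, and $\tr f_n$ is an affine function of $Z$ that is nonzero with probability tending to $1$. Hence $d^*_{n,k}\to1$.

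Apply this with $\gamma=1$ and with $k^3/n$ growing slowly enough. By Proposition \ref{window}, $\Psi_\beta(t,0)\to1$ as $t\to\infty$.

It suffices to check \eqref{profile} along sequences for which $\gamma$ converges and $k/n^{1/3}\to t\in[0,\infty]$. The case $t=0$ follows from Theorem \ref{rate}(a). The case $0<t<\infty$ is Proposition \ref{window}, and the case $t=\infty$ has just been treated.
\end{proof}

\section{General potentials}\label{s:gen}

Consider now the density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta nV(x_i)/2}$. We make the usual regular one-cut assumptions:
\begin{itemize}
\item $V$ is real analytic on $\RR$, and $\liminf_{|x|\to\infty}V(x)/(2\log|x|)>1$;
\item the equilibrium measure is $d\sigma=d\sigma_0/w$, with $w$ positive and analytic near $[-1,1]$;
\item $V(x)-2\int\log|x-y|\,\sigma(dy)$ attains its minimum only on $[-1,1]$.
\end{itemize}
Define the deviation $\mu$ by $\mu(1)=0$ and
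\begin{equation}\label{mugen}
\mu(T_l)=\tfrac14\sigma\big((wU_{l-1})'\big)=\tfrac14\big(1+(-1)^l\big)+\tfrac14\sigma_0\big(U_{l-1}w'/w\big).
\end{equation}
The last term decays exponentially in $l$. Thus $\mu$ differs from the earlier deviation by a measure with bounded density in $\theta$. Define $Z_l$ by \eqref{Z}, define $d_{n,k}$ as before, and put $N_\pm=(n/w(\pm1))^{1/3}$.

\begin{theorem}\label{univ}
Under these assumptions, \eqref{profile} holds for every $\beta>0$.
\end{theorem}

We use two published facts.
\begin{enumerate}
\item[(V1)] For each $\delta>0$, $\PP(\max_i|x_i|>1+\delta)=O(e^{-cn})$ for some $c>0$ \cite[Proposition 2.1]{BG}.
\item[(V2)] For each $f\in C_c^\infty(\RR)$, $\E e^{\nu(f)}$ converges to a finite limit \cite{BLS}; see \cite{J} for polynomial $V$.
\end{enumerate}

\begin{proof}
By monotonicity in $k$ and the properties of $\Psi_\beta$, it suffices to prove Proposition \ref{window} for this ensemble, with $\cS=\{+,-\}$. The new difficulty is that $\cL$ no longer lowers the degree.

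\emph{Step 1: making $w$ a polynomial.} The equilibrium condition $\mathrm{p.v.}\int\sigma(dy)/(x-y)=V'(x)/2$ is equivalent to
\begin{equation}\label{EL}
\tfrac12w(x)V'(x)=2x+\int w[x,y]\,\sigma(dy).
\end{equation}
This identity extends analytically to a neighborhood of $[-1,1]$.

Truncate the Chebyshev series of $w$ at a degree $\ell\le C_0\log n$, so that the error is $O(n^{-3})$ on a fixed complex neighborhood of $[-1,1]$. Normalize the truncation $\tilde w$ so that $\sigma_0/\tilde w$ has mass one. Define $\widetilde V$ from $\tilde w$ by \eqref{EL}, with $\widetilde V(0)=V(0)$. Then $\widetilde V-V=O(n^{-3})$ near $[-1,1]$.

Put $M=1+4C_0$, fix a small $\lambda<1/(8M)$, and let $\mathcal I=[-\cosh\lambda,\cosh\lambda]$. By (V1), conditioning all points to lie in $\mathcal I$ costs $o(1)$ in total variation. Replacing $V$ by $\widetilde V$ then changes the density by a factor $1+O(1/n)$. It changes the centering of each $Z_l$ by $O(n^{-2})$.

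We may therefore work with this ensemble on $\mathcal I^n$ and drop the tildes. It satisfies (V1), and $\sup_n\E e^{|\nu(f)|}<\infty$ for every $f\in C^\infty(\mathcal I)$.

Apply the uniform boundedness principle to the maps $f\mapsto\nu(f)$, from $C^\infty(\mathcal I)$ to the exponential Orlicz spaces. It gives $\|\nu(f)\|_{L^r}\le Cr\|f\|_{C^m(\mathcal I)}$ for some fixed $m$. Hence $\|Z_p\|_{L^r}\le Cre^{2\lambda p}$. By H\"older's inequality, for all $r,K'\ge1$,
\begin{equation}\label{apriori}
\sum_{|\p|\le K'}\E|Z_{p_1}\cdots Z_{p_r}|\le(C_\lambda r)^re^{3\lambda K'}.
\end{equation}

\emph{Step 2: integration by parts.} For $h=wU_{l-1}$, the divergence of $\sum_ih(x_i)\partial_i$ is now
\[
\frac1\alpha\Big(\sum_{i,j}h[x_i,x_j]+(\alpha-1)\tr h'-n\tr(hV')\Big).
\]
The $n^2$ term vanishes by the equilibrium condition. By \eqref{dd} and \eqref{EL}, $\int h[x,y]\sigma(dy)=\frac12hV'-2T_l$. In view of \eqref{mugen}, Lemma \ref{ibp} holds for functions vanishing near the boundary of $\mathcal I^n$, with $(wU_{l-1})'$ in place of $wU'_{l-1}$.

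The sums $\sum_j(1+j^2)|w_j|$ are bounded in $n$, so \eqref{gh} still holds. The correction to $\mu_p$ in \eqref{mugen} is uniformly summable and is absorbed in the error terms. Thus Lemma \ref{coef} holds with the same functions $\mathsf c$, and with constants depending on $V$. In \eqref{tri}, each upper bound increases by $\ell$.

Let $\Theta=\prod_i\vartheta(x_i)$, where $\vartheta$ is a smooth cutoff supported inside $\mathcal I$ and equal to $1$ near $[-1,1]$. Then $\Theta=1$ outside an event of probability $O(e^{-cn})$. Identity \eqref{stein} holds with $\Theta\chi$ in place of $\chi$, and with $\Theta\rho+\chi R\,(D_l\Theta)_{l\le k}$ in place of $\rho$. For $k\asymp n^{1/3}$, both changes are exponentially small in $L^2$. Likewise, Lemma \ref{ibp} holds for monomials of degree $O(n^{1/3})$ in the $Z_p$, up to an error $e^{-cn}n^{O(n^{1/3})}$.

\emph{Step 3: moments.} Let $K\asymp n^{1/3}$, and let $c$ be as in the proof of Lemma \ref{mom}. Stop the iteration after $j_*=\lfloor K/\log K\rfloor$ steps. For large $n$, all degrees that occur are at most $K'=K+j_*\ell\le MK$.

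Successive degrees now satisfy $d_{i+1}<d_i+\ell$. For a sequence of length $j\le j_*$, the numbers $d_i+(j-i)\ell$ are strictly decreasing and at most $K'$. So \eqref{maj} holds for $j\le j_*$, with majorants defined using $K'$.

Each array has at most $2^{K'}$ entries, so the boundary errors of Step 2 sum to $o(1)$. Hence
\[
\E\langle c,Z\rangle=\sum_{j<j_*}(\cL^jc)_0+\E\langle\cL^{j_*}c,Z\rangle+o(1).
\]
By \eqref{maj} and \eqref{apriori}, the remainder is at most
\[
\frac{C^{j_*}\sqrt{(r+j_*)!}}{j_*!}\ e^{3\lambda MK}\max_{0\le r'\le r+j_*}\frac{(C_\lambda r')^{r'}}{K^{r'/2}\sqrt{r'!}} .
\]
The maximum is at most $1$ for large $n$, since $j_*=o(K)$. The first factor is $e^{-(1/2+o(1))K}$, and $3\lambda M<3/8$. The remainder therefore tends to zero. This proves Lemma \ref{mom} for $K\asymp n^{1/3}$, and Lemma \ref{fact} with the same functional $\mathfrak m$.

\emph{Step 4: conclusion.} The proofs of Proposition \ref{airy}, the two claims and Proposition \ref{window} use only the statements just recovered and the following properties:
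\begin{itemize}
\item $w\,d\sigma=d\sigma_0$, and $w(x_i)>0$ for all $i$;
\item the density of $\sigma$ in $\theta$ is at most $C\theta^2$, and $w$ is equicontinuous at each edge;
\item $\mu$ is $\frac14(\delta_1+\delta_{-1})$ plus a measure with bounded density in $\theta$;
\item $A$ and $B$ depend only on $Z_1,\dots,Z_{3k}$.
\end{itemize}
All four hold here, the last because $\ell\le k$ for large $n$.
\end{proof}

\section{Remarks and open problems}

The lower bounds in Theorem \ref{rate} come from a single linear statistic. The range $k=o(n^{1/3})$ is therefore also sharp for a one-dimensional central limit theorem in total variation that is uniform over polynomials of degree at most $k$.

For general potentials we have proved the profile but not the quantitative bounds of Theorem \ref{rate}. We expect the order $k^3/n$ there as well. At an edge where the density vanishes faster than a square root, both the scale and the profile should change.

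Finally, Theorem \ref{main} shows that the Airy wave trace has a density with respect to white noise on every bounded interval. The proof gives no formula for this density. It would be interesting to find one, even for $\beta=2$, and to determine how fast $1-\Psi_\beta(t,0)$ decays.

\begin{thebibliography}{99}

\bibitem{AHMP} J. Angst, R. Herry, D. Malicet and G. Poly. Sharp total variation rates of convergence for fluctuations of linear statistics of $\beta$-ensembles. arXiv:2403.17211.

\bibitem{BLS} F. Bekerman, T. Lebl\'e and S. Serfaty. CLT for fluctuations of $\beta$-ensembles with general potential. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{BG} G. Borot and A. Guionnet. Asymptotic expansion of $\beta$ matrix models in the one-cut regime. \emph{Comm. Math. Phys.} 317, 2013.

\bibitem{BEY} P. Bourgade, L. Erd\H{o}s and H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.

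\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

\bibitem{DE02} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.} 43, 2002.

\bibitem{DE} I. Dumitriu and A. Edelman. Global spectrum fluctuations for the $\beta$-Hermite and $\beta$-Laguerre ensembles via matrix models. \emph{J. Math. Phys.} 47, 2006. arXiv:math-ph/0510043.

\bibitem{FS} O. Feldheim and S. Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} 20, 2010.

\bibitem{GS} V. Gorin and M. Shkolnikov. Stochastic Airy semigroup through tridiagonal matrices. arXiv:1601.06800.

\bibitem{J} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.

\bibitem{JL} K. Johansson and G. Lambert. Multivariate normal approximation for traces of random unitary matrices. arXiv:2002.01879.

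\bibitem{LLW} G. Lambert, M. Ledoux and C. Webb. Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47, 2019.

\bibitem{LVX} Y. Li, B. Valk\'o and J. Xu. Soft edge limit of the Laguerre beta-ensemble at the lower edge. arXiv:2607.08536.

\bibitem{NP} I. Nourdin and G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem{So} A. Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} 207, 1999.

\bibitem{W} C. Webb. Linear statistics of the circular $\beta$-ensemble, Stein's method, and circular Dyson Brownian motion. \emph{Electron. J. Probab.} 21, 2016.

\bibitem{Zh} A. Zhang. Almost-optimal CLT for G$\beta$E via Lorentzian polynomials. arXiv:2610.24211.

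\end{thebibliography}

\end{document}
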